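\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theoremintro}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\OO}{\mathcal O}

\begin{document}

\title[Cubic hypersurface bundles]{Stable irrationality of cubic
hypersurface bundles of arbitrarily large relative dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

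\begin{abstract}
We prove that a very general hypersurface of bidegree $(2,3)$ in
$\P^m\times\P^n$, with $m\geq 2$ and $n\geq m+2$, is neither retract
rational nor stably birational to a variety of smaller dimension.
There is no upper bound on $n$ and no restriction on the
characteristic. More generally, this holds for very general cubic
hypersurface bundles of large relative dimension over any base of
dimension at least two, as soon as their coefficients generate
$2$-jets at one point. The same statement with $1$-jets is false.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an integral variety over an algebraically closed field. We
say that $X$ is a \emph{retract} of a variety $T$ if the inclusion of
some dense open subset of $X$ into $X$ factors through an open subset
of $T$. Retracts of affine spaces are called \emph{retract rational}.
We call $X$ \emph{stably minimal} if it is not a retract of
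$Z\times\A^l$ for any $l\geq 0$ and any variety $Z$ with
$\dim Z<\dim X$. A stably minimal variety of positive dimension is not
ruled, is not retract rational, and is not stably birational to any
variety of smaller dimension.

The specialization method of Voisin \cite{Voi} and
Colliot-Th\'el\`ene--Pirutka \cite{CTP}, in the form given to it by
Schreieder \cite{Sch}, has recently produced results that are uniform
in the dimension. Very general hypersurfaces of degree $d$ and any
positive dimension are stably irrational, by Hotchkiss \cite{Hot} for
$d\geq5$ and by B\"ohning, von Bothmer, Pirutka, and Zhang \cite{BBPZ}
for $d=4$. For cubics, stable irrationality is known for the very
general threefold \cite{EGS} and is open in higher dimension.

One can ask the same question for total spaces of families of cubics.
The basic examples are the hypersurfaces of bidegree $(a,3)$ in
$\P^m\times\P^n$. They are rational for $a=1$, so the critical case is
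$a=2$. Stable irrationality of the very general complex hypersurface
of bidegree $(2,3)$ was proved by B\"ohning and von Bothmer \cite{BB}
in $\P^2\times\P^2$, by Auel, B\"ohning, and Pirutka \cite{ABP} in
$\P^2\times\P^3$, and by Nicaise and Ottem \cite{NO} in
$\P^1\times\P^4$. For further results on fibrations and on products of
projective spaces, see \cite{AO,FL,KO,LZ,LX,Moe}. To our knowledge,
the results in the literature on cubic bundles over a fixed rational
base all require an upper bound on the dimension of the fibers. We
remove this bound when the base has dimension at least two.

\begin{theoremintro}\label{thm:bidegree}
Let $k$ be an uncountable algebraically closed field. Let $m\geq2$,
$n\geq m+2$, $a\geq2$, and $d\geq3$. A very general hypersurface of
bidegree $(a,d)$ in $\P^m\times\P^n$ over $k$ is stably minimal.
\end{theoremintro}

Together with the two results of \cite{BB} and \cite{ABP} quoted
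above, this shows that a very general complex hypersurface of bidegree
$(2,3)$ in $\P^2\times\P^n$ is stably irrational for every $n\geq2$.
These varieties are conic bundles over $\P^n$ whose discriminant has
degree $9$, independently of $n$. We also obtain smooth examples over
$\Q$, see Remark~\ref{rem:Q}.

Theorem~\ref{thm:bidegree} is the case $S=\P^m$, $E=\OO^{n+1}$,
$M=\OO(a)$ of the following statement. We write $\P(E)$ for the bundle
of lines in $E$.

\begin{theoremintro}\label{thm:bundle}
Let $S$ be a smooth projective variety of dimension $m\geq2$ over an
uncountable algebraically closed field $k$. Let $E$ be a vector bundle
of rank $n+1\geq m+3$ on $S$, let $M$ be a line bundle, and let
$d\geq3$. Assume that $\mathcal F=\Sym^d(E^\vee)\otimes M$ is globally
generated and that
\[
H^0(S,\mathcal F)\longrightarrow \mathcal F/\mathfrak m_o^3\mathcal F
\]
is surjective for some closed point $o\in S$. Then the hypersurface in
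$\P(E)$ defined by a very general section of $\mathcal F$ is stably
minimal.
\end{theoremintro}

Bidegree $(1,3)$ shows that $\mathfrak m_o^3$ cannot be replaced by
$\mathfrak m_o^2$. Some lower bound on $n$ is also needed. If
$m\geq 2^n$, a general hypersurface of bidegree $(2,3)$ is a quadric
bundle over $\P^n$ with a rational section, by the Tsen--Lang theorem,
and is therefore rational.

The proof has three parts. In \S\ref{sec:double}, we study the affine
cubic
\[
x_0^2+x_0x_1^2+x_1x_2^2+\dots+x_{N-1}x_N^2+t=0,
\]
which depends on a single parameter $t$. We show that its generic
point is not rationally equivalent to a $0$-cycle supported on a
divisor. The argument is an induction over double covers, each of
which uses a new parameter, followed by a rescaling that merges all
the parameters into one. Inductions that raise the dimension at fixed
degree were used by Colliot-Th\'el\`ene \cite{CT} for cubics over
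fields with many parameters, and by Moe \cite{Moe} and
Lange--Schreieder \cite{LS} over algebraically closed fields. Our
inductive step is a ramified analogue of the obstruction of Pavic and
Schreieder \cite{PS}.

In \S\ref{sec:degeneration}, we let $t$ be a function on a curve of
positive genus. Then $t$ is constant on every rational curve, and
specialization of $R$-equivalence (cf.\ \cite{Kol}) gives a criterion
for stable minimality. As in \cite{LS,LZ}, only an open part of the
special fiber has to be known.

In \S\ref{sec:bundles}, we construct the required degeneration. As in
\cite{BBPZ}, it is a chart of a weighted blow up along a nonlinear
subvariety, here an elliptic curve in $\P^2\times\P^2$.

Our results do not cover cubic hypersurfaces themselves or bundles
over $\P^1$. Nor do we decide whether the varieties above admit a
decomposition of the diagonal.

\section{Double covers and zero-cycles}\label{sec:double}

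For a scheme $Y$ of finite type over a field $K$ and a field extension
$L/K$, put
\[
\overline{\CH}_0(Y,L)=\CH_0(Y_L)\big/
\bigl(2\,\CH_0(Y_L)+\mathrm{im}\,\CH_0(Y)\bigr).
\]
If $Y$ is integral, its generic point defines a $K(Y)$-point
$\delta_Y$.

\begin{defi}
An integral $K$-scheme $Y$ of finite type is \emph{essential} if the
class of $\delta_Y$ in $\overline{\CH}_0(Y^\circ,K(Y))$ is nonzero for
every dense open subset $Y^\circ\subset Y$.
\end{defi}

This property depends only on the extension $K(Y)/K$. We use two
standard facts.

\begin{itemize}
\item[(S)] For a scheme of finite type over a discrete valuation ring,
taking closures and intersecting with a uniformizer defines a
specialization map from $\CH_0$ of the generic fiber to $\CH_0$ of the
special fiber. Over a two-dimensional regular local ring with regular
parameters $\alpha,\beta$, specializing first along $\alpha$ and then
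along $\beta$ gives the same map as the opposite order, because
intersections with Cartier divisors commute. See
\cite[\S2.4, \S20.1, \S20.3]{Ful}.

\item[(T)] Let $f,g$ be nonzero rational functions on an excellent
normal integral scheme. For a prime divisor $\Gamma$, with
$a=\ord_\Gamma f$ and $b=\ord_\Gamma g$, let
\[
\partial_\Gamma(f,g)=(-1)^{ab}(g^a/f^b)|_\Gamma
\]
be the tame symbol. Then $\sum_\Gamma\dv\,\partial_\Gamma(f,g)=0$ as a
cycle of codimension two \cite[Proposition~1]{Kat}.
\end{itemize}

\begin{prop}\label{prop:double}
Let $B\subset\A^r_K$ be a dense affine open subset, with $r\geq1$, and
let $G\in\OO(B)$ be nonzero. Assume that $Y=\{G=0\}$ is integral and
essential. Then
\[
X=\{sy^2=G\}\subset (B\times\A^1)_{K((s))}
\]
is integral and essential over $K((s))$.
\end{prop}

\begin{proof}
Put $K'=K((s))$. The function $G/s$ has $s$-adic Gauss valuation $-1$,
so it is not a square in $K'(B)$. Hence $X$ is integral. Let
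$L=K'(X)$, and let $\pi:X\to B_{K'}$ be the projection, which is
finite.

Suppose that $X$ is not essential. Since $\dim X\geq1$, a $0$-cycle
defined over $K'$ is supported on a proper closed subset. By the
localization sequence, we obtain a relation
\begin{equation}\label{eq:relation}
\delta_X=z\quad\text{in }\CH_0(X_L)/2,
\end{equation}
where $z$ is supported on $\pi^{-1}(D)_L$ for a hypersurface
$D\subset B_{K'}$. We may assume that $D$ is defined by an element
$H\in\OO(B)\otimes_KK[[s]]$ that is divisible by $G$ and not by $s$.
Put $\mathcal D=\{H=0\}\subset B_{K[[s]]}$. After shrinking $B$ around
the generic point of $Y$, we may also assume that the special fiber of
$\mathcal D$ has support $Y$.

\smallskip\noindent\emph{Step 1. Two valuations on $L$.}
Write $\delta_X=(\xi,\eta)$, with $\xi\in B(L)$, and put
\[
\alpha=G(\xi),\qquad\beta=\eta^{-1},\qquad
\text{so that }s=\alpha\beta^2 .
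\]
Let $A$ be the localization of
$(\OO(B)\otimes_KK[[s]])[\beta]/(s-G\beta^2)$ at the prime ideal
$(s,G,\beta)$. It is an excellent regular local ring with regular
parameters $\alpha,\beta$ and fraction field $L$. Moreover,
\[
A/(\alpha)=K(Y)[\beta]_{(\beta)},\qquad A/(\beta)=\OO_{B,Y}.
\]
Put $O=A_{(\alpha)}$. This discrete valuation ring has residue field
$\kappa=K(Y)(\beta)$, and both $s$ and $\alpha$ are uniformizers.

\smallskip\noindent\emph{Step 2. A map on $0$-cycles.}
For a closed point $P\in X_L$, let $\Gamma_P$ be the normalization, in
the field $L(P)$, of the closure of $\pi(P)$ in $B_O$. It is finite
over $B_O$. For $f\in L(P)^\times$, let $\dv_P(f)\in Z_0(B_\kappa)$ be
the push-forward of the divisor of $f$ on $\Gamma_P$. Define
\[
\rho:Z_0(X_L)\longrightarrow Z_0(Y_\kappa),\qquad
\rho(P)=
\begin{cases}
\dv_P(G)&\text{if }G(P)\neq0,\\
\dv_P(s)&\text{if }G(P)=0.
\end{cases}
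\]
In both cases the cycle is supported on $Y_\kappa$.

\smallskip\noindent\emph{Step 3. The map $\rho$ induces a homomorphism
$\CH_0(X_L)/2\to\overline{\CH}_0(Y,\kappa)$.}
Let $C\subset X_L$ be an integral closed curve and let
$f\in L(C)^\times$. If $G$ vanishes on $C$, then $\rho(\dv f)$ is the
specialization of the rationally trivial cycle $\pi_*\dv f$ on $Y_L$,
so it is rationally trivial on $Y_\kappa$.

Otherwise, let $\nu:\mathcal C\to B_O$ be the normalization in $L(C)$
of the closure of $\pi(C)$. The morphism $\nu$ is finite. The generic
fiber of $\mathcal C$ is the normalization $\tilde C$ of $C$, and the
special fiber is empty or of pure dimension one. For a prime divisor
$\Gamma\subset\mathcal C$, put
\[
a=\ord_\Gamma f,\qquad b=\ord_\Gamma G\geq0,\qquad
\theta_\Gamma=\nu_*\dv\,\partial_\Gamma(f,G).
\]
Each $\theta_\Gamma$ is a $0$-cycle on $Y_\kappa$. Indeed, if $b=0$
then the tame symbol is $G^a$, and if $b>0$ then $\Gamma$ maps into
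$Y_O$. By (T), we have $\sum_\Gamma\theta_\Gamma=0$.

Suppose first that $\Gamma$ lies in the special fiber.
\begin{itemize}
\item If $b>0$, then $\Gamma$ is finite over $Y_\kappa$, so
$\theta_\Gamma$ is rationally trivial on $Y_\kappa$.
\item If $b=0$, then $\theta_\Gamma=a\,Y_\kappa\cdot\nu_*[\Gamma]$.
Since $B$ is open in an affine space, $\CH_1(B)\to\CH_1(B_\kappa)$ is
surjective. Hence the class of $\theta_\Gamma$ comes from $\CH_0(Y)$.
\end{itemize}
Suppose next that $\Gamma$ is the closure of a point
$P'\in\tilde C$, with image $P\in X_L$. The contribution of $P'$ to
$\dv f$ is $a[L(P'):L(P)]\,P$.
\begin{itemize}
\item If $b=0$, then $\theta_\Gamma=a[L(P'):L(P)]\,\rho(P)$.
\item If $b>0$, then the equation $G=sy^2$ gives
\[
\partial_\Gamma(f,G)=s^a\,\partial_\Gamma(f,y)^2.
\]
As $\Gamma$ maps into $Y_O$, we get
$\theta_\Gamma\equiv a[L(P'):L(P)]\,\rho(P)$ modulo $2Z_0(Y_\kappa)$.
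\end{itemize}
Summing over all $\Gamma$ shows that $\rho(\dv f)=0$ in
$\overline{\CH}_0(Y,\kappa)$.

\smallskip\noindent\emph{Step 4. Conclusion.}
The point $\xi$ extends to a section of $B_O$ with reduction
$(\delta_Y)_\kappa$, and $G(\xi)=\alpha$ is a uniformizer. Therefore
$\rho(\delta_X)=(\delta_Y)_\kappa$.

Now let $P$ be a closed point lying over $D_L$. Then $\Gamma_P$ maps
into $\mathcal D_O$, so every cycle $\dv_P(f)$ is supported on
$Y_\kappa$. If $G(P)\neq0$, we have $\dv_P(G)=\dv_P(s)+2\,\dv_P(y)$.
Thus, in all cases,
\[
\rho(P)\equiv\dv_P(s)\pmod{2Z_0(Y_\kappa)}.
\]
The right side represents the specialization of $\pi_*P$ on
$\mathcal D_O$. Applying $\rho$ to \eqref{eq:relation}, we find
\[
(\delta_Y)_\kappa=\spe_\alpha(\pi_*z)
\quad\text{in }\overline{\CH}_0(Y,\kappa).
\]
Specialize this equality at $\beta=0$, and apply (S) to
$\mathcal D\times_{K[[s]]}A$. This gives
\[
\delta_Y=\spe_\beta\,\spe_\alpha(\pi_*z)
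=\spe_\alpha\,\spe_\beta(\pi_*z)
\quad\text{in }\overline{\CH}_0(Y,K(Y)).
\]
But $\spe_\beta(\pi_*z)$ lies in $\CH_0(Y_{K(B)})$, and $K(B)/K$ is
purely transcendental. So this class comes from $\CH_0(Y)$, and so
does its specialization. Hence $\delta_Y=0$ in
$\overline{\CH}_0(Y,K(Y))$, a contradiction.
\end{proof}

For $N\geq1$, consider the polynomial
\begin{equation}\label{eq:chain}
\Phi(x_0,\dots,x_N)=x_0^2+\sum_{i=1}^Nx_{i-1}x_i^2 .
\end{equation}

\begin{prop}\label{prop:chain}
Let $W$ be a smooth integral curve over an algebraically closed field
$k$, and let $h\in k(W)$ have a simple zero. There is a field
extension $K/k(W)$ such that
\[
\{\Phi(x)+h=0\}\subset(\Gm^{N+1})_K
\]
is integral and essential.
\end{prop}

\begin{proof}
For $0\leq j\leq N$, put $K_j=k((t_0))\cdots((t_j))$ and
\[
F_j=1+t_0x_0^2+\sum_{i=1}^jt_ix_{i-1}x_i^2,\qquad
Y_j=\{F_j=0\}\subset(\Gm^{j+1})_{K_j}.
\]
The scheme $Y_0$ is a closed point of degree two. It is essential,
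because the degree modulo $2$ is defined on
$\overline{\CH}_0(Y_0,K_0(Y_0))$ and takes the value $1$ on
$\delta_{Y_0}$. Apply Proposition~\ref{prop:double} repeatedly, with
\[
B=\Gm^{j},\qquad G=-F_{j-1}/x_{j-1},\qquad s=t_j,\qquad y=x_j .
\]
We conclude that $Y_N$ is integral and essential over $K=K_N$.

Next we find $\tau,\lambda_0,\dots,\lambda_N\in K^\times$ such that
\begin{equation}\label{eq:rescale}
\lambda_0^2=\tau t_0,\qquad
\lambda_{i-1}\lambda_i^2=\tau t_i\quad(1\leq i\leq N).
\end{equation}
Given $\tau$ and $\lambda_N$, the equations with $i\geq1$ determine
$\lambda_{N-1},\dots,\lambda_0$. Raise the equation involving $t_i$ to
the power $(-2)^i$ and multiply over $0\leq i\leq N$. This shows that
the remaining equation is equivalent to
\[
\lambda_N^{2(-2)^N}=\tau^c\vartheta,\qquad\text{where }
c=\sum_{i=0}^N(-2)^i,\quad
\vartheta=\prod_{i=0}^Nt_i^{(-2)^i}.
\]
Since $c$ is odd, there are integers $p,q$ with $2(-2)^Nq-cp=1$, and
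we can choose $p$ to have the sign $(-1)^N$. Then $\tau=\vartheta^p$
and $\lambda_N=\vartheta^q$ give a solution of \eqref{eq:rescale} in
which $\tau$ has positive $t_N$-adic valuation.

Completion at the simple zero of $h$, followed by the substitution
$h\mapsto\tau$, gives embeddings $k(W)\subset k((h))\subset K$. By
\eqref{eq:rescale},
\[
\Phi(\lambda_0x_0,\dots,\lambda_Nx_N)+\tau=\tau F_N(x).
\]
So the scheme in the statement is isomorphic to $Y_N$.
\end{proof}

\section{Special fibers over a curve of positive genus}
\label{sec:degeneration}

Let $T$ be a proper scheme over a field $L$. Two points $p,q\in T(L)$
are \emph{$R$-equivalent} if there are points $p=p_0,\dots,p_e=q$ in
$T(L)$ and $L$-morphisms $f_i:\P^1_L\to T$ with $f_i(0)=p_{i-1}$ and
$f_i(\infty)=p_i$. The next lemma is well known, cf.\ \cite{Kol}. We
recall the proof, since we need it without smoothness assumptions.

\begin{lemm}\label{lem:R}
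Let $\mathcal T$ be a projective scheme over a complete discrete
valuation ring $A$ with residue field $L$. If two rational points of
the generic fiber are $R$-equivalent, then so are their reductions.
\end{lemm}

\begin{proof}
We may assume that the two points lie on a single rational curve, as
the images of $0$ and $\infty$. The rational map
$\P^1_A\dashrightarrow\mathcal T$ becomes a morphism on a surface
$\Sigma$ obtained by finitely many blow ups of closed points
\cite[Theorem~9.2.7]{Liu}. It suffices to show that all $L$-points of
the special fiber of $\Sigma$ are $R$-equivalent. This holds for
$\P^1_A$, and it is preserved by each blow up. Indeed, nonconstant
maps from $\P^1_L$ lift, and the fiber of the blow up over an
$L$-point is either an $L$-point or a copy of $\P^1_L$.
\end{proof}

\begin{prop}\label{prop:criterion}
Let $R$ be a complete discrete valuation ring with fraction field $F$
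and algebraically closed residue field $k$. Let $\mathcal X$ be a
quasi-projective $R$-scheme that is smooth over $R$ along its special
fiber $U$ and has geometrically integral generic fiber $X$. Assume
that there are
\begin{itemize}
\item a morphism $\phi:U\to W$ to a smooth integral curve of positive
geometric genus, and
\item a field extension $K/k(W)$ such that $Y=U\times_WK$ is integral
and essential.
\end{itemize}
Then $X_{\overline F}$ is stably minimal.
\end{prop}

\begin{proof}
By flatness, $U$ has pure dimension $\dim X$, so $\dim Y=\dim X-1$.

Suppose that $X_{\overline F}$ is a retract of $Z\times\A^l$, with
$\dim Z<\dim X$. Write the factorization as
\[
X^\circ\xrightarrow{\ (\iota_1,\iota_2)\ }\Omega
\xrightarrow{\ \psi\ }X_{\overline F},
\qquad\Omega\subset Z\times\A^l .
\]
Choose a general point $c\in\A^l(\overline F)$. After shrinking
$X^\circ$, we have $(\iota_1(x),c)\in\Omega$ for all $x\in X^\circ$.
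Replacing $F$ by a finite extension, which does not change $U$, we may
assume that all these data are defined over $F$.

Embed $\mathcal X$ as an open subscheme of a projective $R$-scheme
$\overline{\mathcal X}$. Let $D\subset\overline{\mathcal X}_F$ be the
closure of $\psi(\Omega\cap(Z\times\{c\}))$. For every field extension
$F'/F$, each point $x\in X^\circ(F')$ is $R$-equivalent on
$\overline{\mathcal X}_{F'}$ to a point of $D(F')$. To see this, apply
$\psi$ to the line in $\{\iota_1(x)\}\times\A^l$ joining $\iota_2(x)$
to $c$. Let $D_0$ be the special fiber of the closure of $D$ in
$\overline{\mathcal X}$. Then $\dim D_0\leq\dim Z<\dim X$. Hence
\[
T=(D_0\cap U)\times_WK
\]
is a proper closed subset of $Y$.

Put $L=K(Y)$. The point $\delta_Y$ defines a point $p\in U(L)$, and
$Y_L$ is the fiber of $U_L\to W_L$ over $\phi(p)$. Choose a complete
discrete valuation ring $A\supset R$ with the same uniformizer and
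with residue field $L$ \cite[$0_{\mathrm{III}}$, 10.3.1]{EGA}. In
\'etale coordinates at $p$, Hensel's lemma identifies the lifts of $p$
to $\mathcal X(A)$ with a translate of $\mathfrak m_A^{\oplus\dim X}$.
These lifts are Zariski dense, so one of them has its generic point in
$X^\circ$. By Lemma~\ref{lem:R}, the point $p$ is $R$-equivalent, on
the special fiber $\overline{\mathcal X}_L$, to a point $q\in D_0(L)$.
Let $p=p_0,\dots,p_e=q$ and $f_1,\dots,f_e$ be a chain joining them.

We claim that each $p_i$ lies in $Y(L)$ and has class $\delta_Y$ in
$\CH_0(Y_L)$. Assume this for $p_{i-1}$. Then $J=f_i^{-1}(U_L)$ is an
open neighborhood of $0$ in $\P^1_L$, and $J\to U_L$ is proper. Since
$W$ has positive genus, the composite $J\to W_L$ is constant. We thus
have a proper morphism $J\to Y_L$. Push forward the divisor of the
standard coordinate on $J$. If $\infty\notin J$, we get
$\delta_Y=[p_{i-1}]=0$ in $\CH_0(Y_L)$, which is impossible because
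$Y$ is essential. So $\infty\in J$ and $[p_{i-1}]=[p_i]$. This proves
the claim.

It follows that $q\in T(L)$ and $\delta_Y=[q]$. Hence $\delta_Y$
vanishes in $\CH_0((Y\smallsetminus T)_L)$, a contradiction.
\end{proof}

\section{Hypersurface bundles}\label{sec:bundles}

Fix $m\geq2$ and $n\geq m+2$, and put $N=m+n-2$. Let
$u=(u_1,\dots,u_m)$ and $v=(v_1,\dots,v_n)$ be coordinates on
$\A^m\times\A^n$. Let $\mathcal P\subset k[u,v]$ be the space of
polynomials of degree at most $2$ in $u$ and at most $3$ in $v$.

\subsection{An elliptic curve}

\begin{lemm}\label{lem:curve}
There are polynomials $e_0,\dots,e_N,h\in k[u,v]$ such that:
\begin{enumerate}
\item the scheme $W=\{e_0=\dots=e_N=0\}\subset\A^{m+n}$ is a smooth
integral curve of geometric genus one;
\item the restriction of $h$ to $W$ has a simple zero;
\item both $h$ and $\Phi(e_0,\dots,e_N)$ belong to $\mathcal P$.
\end{enumerate}
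\end{lemm}

\begin{proof}
Let $b_1,b_2,b_3,h$ be general polynomials of degree at most one in
$(u_1,u_2)$ and at most one in $(v_1,v_2)$. They are affine equations
of general hyperplane sections of the Segre variety $\P^2\times\P^2$.
By Bertini's theorem, the first three cut out a smooth connected
curve, which meets the affine chart and is transverse to $\{h=0\}$.
The curve has genus one by adjunction.

Let $e_0,e_2,\dots,e_{2m}$ be the $m+1$ polynomials
\[
b_1,\ b_2,\ b_3,\ u_3,\dots,u_m .
\]
This is possible because $2m\leq N$. Let the other $n-2$ polynomials
$e_i$ be $v_3,\dots,v_n$. Then (1) and (2) hold.

Each $e_i$ has degree at most one in $u$ and at most one in $v$. Of
two consecutive polynomials $e_{i-1},e_i$, at most one involves $u$.
Hence $e_0^2$ and all the products $e_{i-1}e_i^2$ lie in $\mathcal P$.
This gives (3).
\end{proof}

Define weights by
\[
\omega=2^{N+1},\qquad\omega_0=2^N,\qquad
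\omega_i=(\omega-\omega_{i-1})/2\quad(1\leq i\leq N).
\]
By induction, $0<\omega_i<\omega$ and $\omega_i$ is an integer
divisible by $2^{N-i}$. We have
\begin{equation}\label{eq:weights}
\Phi(\epsilon^{\omega_0}x_0,\dots,\epsilon^{\omega_N}x_N)
=\epsilon^{\omega}\,\Phi(x).
\end{equation}

\subsection{The degeneration}

\begin{proof}[Proof of Theorem~\ref{thm:bundle}]
Put $V=H^0(S,\mathcal F)$, and write $X_\sigma\subset\P(E)$ for the
hypersurface defined by a section $\sigma$. Since $\mathcal F$ is
globally generated of rank greater than $m$, a general section
vanishes nowhere and defines a smooth hypersurface in the fiber over
$o$. So $X_\sigma\to S$ is flat with geometrically integral generic
fiber, and $X_\sigma$ is geometrically integral.

Stable minimality is unchanged by extension of algebraically closed
fields, since a retraction can be spread out and specialized. Choose a
countable algebraically closed subfield $k_0\subset k$ over which $S$,
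$E$, and $M$ are defined, and a basis of $V$ defined over $k_0$. A
very general section has coordinates that are algebraically
independent over $k_0$. All such sections, over any algebraically
closed field, give base changes of one variety, namely the geometric
generic member over $k_0$. It therefore suffices to treat one section
over $k((\epsilon))$ whose coordinates are algebraically independent
over $k$.

Put $R=k[[\epsilon]]$ and $F=k((\epsilon))$. Choose an affine
neighborhood $S^\circ$ of $o$ on which $E$ and $M$ are trivial, and on
which the ideal of $o$ is generated by $m$ functions $z_1,\dots,z_m$.
On the chart $S^\circ\times\A^n\subset\P(E)$, sections of $\mathcal F$
are polynomials of degree at most $d$ in $v$, with coefficients in
$\OO(S^\circ)$. By the hypothesis on jets, for all multi-indices with
$|I|\leq2$ and $|J|\leq3$ there is a section $\sigma_{IJ}\in V$ with
\[
\sigma_{IJ}\equiv z^Iv^J\pmod{(z_1,\dots,z_m)^3}.
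\]

Consider the affine $R$-scheme
\[
\mathcal Z=\{z_i=\epsilon^{\omega+1}u_i,\ 1\leq i\leq m\}
\subset(S^\circ\times\A^m\times\A^n)_R .
\]
Its generic fiber is $(S^\circ\times\A^n)_F$ and its special fiber is
$\A^m\times\A^n$. It is smooth over $R$ by the Jacobian criterion. For
$f=\sum c_{IJ}u^Iv^J\in\mathcal P$, put
\[
\sigma(f)=\sum c_{IJ}\,\epsilon^{-(\omega+1)|I|}\sigma_{IJ}
\in V\otimes_kF .
\]
Since $|I|\leq2$, this defines a regular function on $\mathcal Z$ that
is congruent to $f$ modulo $\epsilon^{\omega+1}$.

Take $e=(e_0,\dots,e_N)$ and $h$ as in Lemma~\ref{lem:curve}. Choose
$g\in V\otimes_kR$ with coordinates that are algebraically independent
over $k(\epsilon)$, and put
\[
\sigma=\sigma(\Phi(e))+\epsilon^{\omega}\sigma(h)
+\epsilon^{\omega+1}g .
\]
The coordinates of $\sigma$ are algebraically independent over $k$. On
$\mathcal Z$, we have
\[
\sigma=\Phi(e)+\epsilon^{\omega}h+\epsilon^{\omega+1}g'
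\]
for some $g'\in\OO(\mathcal Z)$. Define
$\mathcal X\subset\mathcal Z\times\Gm^{N+1}$ by the $N+2$ equations
\begin{equation}\label{eq:model}
e_i=\epsilon^{\omega_i}x_i\quad(0\leq i\leq N),\qquad
\Phi(x)+h+\epsilon g'=0 .
\end{equation}
By \eqref{eq:weights}, the generic fiber of $\mathcal X$ is the open
subset of $X_\sigma\cap(S^\circ\times\A^n)_F$ on which no $e_i$
vanishes. The special fiber is
\[
U=\{\Phi(x)+h=0\}\subset W\times\Gm^{N+1}.
\]

The morphism $\Phi:\Gm^{N+1}\to\A^1$ is smooth. Indeed,
$\partial\Phi/\partial x_N=2x_{N-1}x_N$ is a unit if the
characteristic is not $2$, and $\partial\Phi/\partial x_{N-1}=x_N^2$
is a unit in characteristic $2$. Thus $U$ is smooth of dimension
$N+1$. The scheme $\mathcal Z\times\Gm^{N+1}$ is smooth over $R$ of
relative dimension $2N+3$, so the Jacobian criterion shows that
$\mathcal X$ is smooth over $R$ along $U$. In particular, its generic
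fiber is nonempty, hence a dense open subset of $X_\sigma$.

By Proposition~\ref{prop:chain}, the generic fiber of $U\to W$ becomes
integral and essential over some extension of $k(W)$.
Proposition~\ref{prop:criterion} now shows that
$(X_\sigma)_{\overline F}$ is stably minimal.
\end{proof}

\begin{rema}\label{rem:Q}
For $m\geq2$ and $n\geq m+2$, there are smooth hypersurfaces of
bidegree $(2,3)$ in $\P^m\times\P^n$ that are defined over $\Q$ and
are stably minimal over $\C$. Choose $e$ and $h$ in
Lemma~\ref{lem:curve} with integer coefficients, and choose a prime
$p$ modulo which the conclusions of the lemma still hold. For a
general $g\in\Z[u,v]$ of bidegree at most $(2,3)$, the equation
\[
\Phi(e)+p^{\omega}h+p^{\omega+1}g=0
\]
defines a smooth hypersurface in $\P^m\times\P^n$. Let $R$ be the ring
of Witt vectors of $\overline{\mathbb F}_p$. Then
Proposition~\ref{prop:criterion} applies to the model
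\eqref{eq:model}, with $\mathcal Z=\A^{m+n}_R$, $\epsilon=p$, and
$g'=g$.
\end{rema}

\end{document}
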